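\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{observation}[equation]{Observation}
\newtheorem{notation}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\newcommand{\id}{\mathrm{id}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Kb}{\mathbf{K}^b}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
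\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\sSBim}{\mathrm{sSBim}}
\newcommand{\mg}{\mathsf{m}}
\newcommand{\spl}{\mathsf{s}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}

\title{A braided tensor product of 2-representations of $\gl_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this note we construct a tensor product of polynomial $2$-representations of $\gl_N$, that is, of modules over the $2$-category of singular Soergel bimodules which categorifies the $q$-Schur algebra. It makes them into an $\EE_2$-monoidal $(\infty,2)$-category. The weight categories of a product are glued from products of weight categories, the Chevalley functors act through a categorified coproduct, and the braiding lifts the $R$-matrix. We also show that every finitary graded $2$-representation of the Khovanov--Lauda--Rouquier $2$-category of $\fsl_N$ is polynomial for suitable $\gl_N$-weights, and that a product of finitary $2$-representations is finitary.
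\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Crane and Frenkel \cite{CF} proposed to obtain four-dimensional field theories from categorified quantum groups. The representation theory which this calls for was founded in \cite{CR,KL,Rou08}. A \emph{$2$-representation} has weight categories in place of weight spaces, and the Chevalley generators act on it by functors. A basic problem of the subject, going back to \cite{CF,Rou08}, is to construct a tensor product of $2$-representations, with coherent associativity and a braiding, which lifts the coproduct and the $R$-matrix.

Tensor products of irreducible modules were categorified in \cite{BFK,FKS,WebKnot}, and Losev and Webster \cite{LoWe} characterized these categorifications by a filtration axiom. Those constructions do not take $2$-representations as their input. Operations that do were constructed by Manion and Rouquier \cite{MR} for the positive half of $\gl(1|1)$, and by McMillan \cite{McM} for $\fsl_2$ when one factor is the two-dimensional $2$-representation. Rouquier has announced a general $A_\infty$ construction, which we have not seen in print. To our knowledge, no braided monoidal structure was known on the $2$-representations considered below, even for $N=2$.

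In this paper we solve the problem for \emph{polynomial} $2$-representations of $\gl_N$ (Definition~\ref{def:poly}). The method comes from the braiding on complexes of Soergel bimodules constructed in \cite{LMRSW}. In his spectral version of that theorem, Liu \cite{Liu} isolates the local input: two fiber sequences, coming from the two cells of $\mathbb{P}^1$, and the sliding of Bott--Samelson bimodules through Rouquier complexes. We use the same input to decompose induced modules over Hecke categories. This lets us carry the braiding over to $2$-representations of fixed rank.

Our main result is the following:

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:introA}
Over a field of characteristic zero, the $(\infty,2)$-category $\Rep_N$ of polynomial $2$-representations of $\gl_N$ has an $\EE_2$-monoidal structure $\odot$ such that:
\begin{enumerate}
\item The weight category $(M\odot P)_\lambda$ has a semiorthogonal decomposition with pieces $M_\mu\otimes P_\nu$, for $\mu+\nu=\lambda$.
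\item On these pieces $E_i$ acts as an extension of $1\otimes E_i$ by $E_i\otimes K_i$, and $F_i$ acts as an extension of $F_i\otimes 1$ by $K_i^{-1}\otimes F_i$. Here $K_i$ is a grading shift.
\item On Grothendieck groups the braiding is the $R$-matrix, up to an explicit power of $q$.
\item If $M$ and $P$ consist of complexes over additive (respectively finitary) $2$-representations, then so does $M\odot P$.
\end{enumerate}
\end{theorem}

A $2$-representation is finitary if it acts on graded projective modules over a finite-dimensional graded algebra. Our second result shows that Theorem~\ref{thm:introA} applies to all of these.

\begin{theorem}[Theorem~\ref{thm:finitary}]\label{thm:introB}
Let $M$ be a finitary $2$-representation of the Khovanov--Lauda--Rouquier $2$-category of $\fsl_N$ whose weights lie in one coset of the root lattice. Then $M$ is polynomial of degree $d$ for every sufficiently large $d$ in the corresponding class modulo $N$.
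\end{theorem}

\begin{remark}
Choosing $d$ amounts to lifting the weights from $\fsl_N$ to $\gl_N$, and we treat this choice as part of the data. We do not prove that the $\fsl_N$ $2$-representation underlying a product is independent of it. We also do not treat other Dynkin types, or compare our product with those of \cite{McM,WebKnot}.
\end{remark}

\begin{remark}
After decategorification, our construction is the classical description of the tensor product as induction of Hecke algebra modules, through Jimbo's Schur--Weyl duality \cite{Jim}. Proposition~\ref{prop:mackey} categorifies Mackey's formula. Closely related categorified bialgebra relations for singular Soergel bimodules appear in \cite{HRW,DW}. Properties (1) and (2) are modeled on the axioms of \cite{LoWe}.
\end{remark}

\textbf{Outline.}
In Section~\ref{sec:sbim} we recall singular Soergel bimodules and their crossings. In Section~\ref{sec:mackey} we study parabolic restriction and prove the Mackey decomposition. In Section~\ref{sec:poly} we define polynomial $2$-representations and prove Theorem~\ref{thm:introB}. Finally, in Section~\ref{sec:product} we construct the product and prove Theorem~\ref{thm:introA}.

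\section{Singular Soergel bimodules}\label{sec:sbim}

In this section we fix conventions and state the known results that we use.

\subsection{The basics of singular Soergel bimodules}

Let $k$ be a field of characteristic zero. Let $\cV$ be the presentably symmetric monoidal $\infty$-category of small, idempotent-complete, stable, $k$-linear $\infty$-categories with a grading shift $(1)$.\footnote{This is $\mathrm{st}_k^{B\mathbb Z}$ in \cite{LMRSW}, to which we refer for the $\infty$-categorical background.} We write $\Hom(X,Y)$ for the graded mapping complex, which records all homological degrees and all grading shifts.

A set of objects \emph{generates} the smallest full stable subcategory which contains it and is closed under retracts and grading shifts. We denote this subcategory by angle brackets. A tensor product in $\cV$ is generated by the objects $X\otimes Y$, and mapping complexes between these are given by the K\"unneth formula. The symmetric monoidal functor $\Kb$ sends an idempotent-complete additive category with a grading shift to its bounded complexes, an object of $\cV$.

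\begin{observation}\label{obs:formal}
We use two standard facts.
\begin{enumerate}
\item A functor in $\cV$ is an equivalence if it is fully faithful on a generating set and its image generates.
\item Suppose that full subcategories $\cD',\cD''\in\cV$ of $\cD$ generate $\cD$, and that $\Hom(\cD',\cD'')=0$. Then every $Y\in\cD$ lies in a unique fiber sequence $Y'\to Y\to Y''$ with $Y'\in\cD'$ and $Y''\in\cD''$. The object $Y'$ represents $\Hom(-,Y)$ on $\cD'$, and $Y''$ corepresents $\Hom(Y,-)$ on $\cD''$.
\end{enumerate}
\end{observation}

A \emph{composition} $\lambda$ of $n$ is a finite sequence of nonnegative integers with sum $n$. It divides $\{1,\dots,n\}$ into consecutive blocks and defines a Young subgroup $S_\lambda\subset S_n$. We write $\lambda\sqcup\mu$ for concatenation, and we insert or delete zeros when convenient. Let $R=k[x_1,\dots,x_n]$ with $\deg x_i=2$, and let $R^\lambda$ be the ring of $S_\lambda$-invariants. The shift $(1)$ lowers degrees by one.

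We regard a graded $R^\mu$--$R^\lambda$-bimodule as a $1$-morphism $\lambda\to\mu$. Composition is written as juxtaposition, and $\boxtimes$ is the tensor product over $k$. The \emph{merge} and the \emph{split} are
\[
\mg_{a,b}=R^{(a,b)}(ab)\colon (a,b)\to(a+b),\qquad \spl_{a,b}=R^{(a,b)}\colon (a+b)\to(a,b).
\]
Merges are associative, and so are splits. There are adjunctions
\begin{equation}\label{eq:adj}
\spl_{a,b}\dashv \mg_{a,b}(-ab),\qquad \mg_{a,b}\dashv \spl_{a,b}(ab).
\end{equation}

\emph{Singular Soergel bimodules} are the retracts of finite sums of shifts of composites of the $1$-morphisms $\id\boxtimes\mg_{a,b}\boxtimes\id$ and $\id\boxtimes\spl_{a,b}\boxtimes\id$. They form a $2$-category $\sSBim_n$. By \cite{Wil}, the indecomposable ones from $\lambda$ to $\mu$ are indexed, up to shift, by $S_\mu\backslash S_n/S_\lambda$. Those from $1^n$ to $1^n$ are the ordinary Soergel bimodules.

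\begin{notation}
Let $\cT_n$ be the $\cV$-enriched category obtained by applying $\Kb$ to the hom categories of $\sSBim_n$. We write $\cT(\lambda,\mu)$ for its category of $1$-morphisms $\lambda\to\mu$, and put $\cH_n=\cT(1^n,1^n)$. By \eqref{eq:adj}, every $1$-morphism $Z$ has both adjoints. We denote the right adjoint by $Z^\vee$. The iterated merge and split are $\mg_\lambda\colon1^n\to\lambda$ and $\spl_\lambda\colon\lambda\to1^n$.
\end{notation}

\begin{observation}\label{obs:retract}
As $R$ is free over $R^\lambda$, the composite $\mg_\lambda\spl_\lambda$ is a nonzero sum of shifts of $\id_\lambda$. Hence every $Z\colon\lambda\to\mu$ is, up to shift, a retract of $\mg_\mu Z_0\spl_\lambda$, where $Z_0=\spl_\mu Z\mg_\lambda\in\cH_n$.
\end{observation}

\subsection{Two fiber sequences and the crossings}

For a simple transposition $t$, let $B_t=R\otimes_{R^t}R(1)$. The unit and the counit of \eqref{eq:adj} give two fiber sequences in $\cH_n$:
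\begin{equation}\label{eq:two}
\Delta_t\to B_t\to R(1),\qquad R(-1)\to B_t\to\nabla_t .
\end{equation}
The Rouquier complexes $\Delta_t$ and $\nabla_t$ are mutually inverse and satisfy the braid relations \cite{Rou06}. We define $\Delta_w$ and $\nabla_w$ by composing along a reduced word for $w$. Let $\cH_\lambda\subset\cH_n$ be generated by the composites of the $B_t$ with $t\in S_\lambda$. It contains $\mg_\lambda^\vee\mg_\lambda$, which is a shift of $R\otimes_{R^\lambda}R$.

\begin{lemma}\label{lem:orth}
The following hold, where $\leq$ is the Bruhat order.
\begin{enumerate}
\item $\Hom(\Delta_y,\nabla_z)=0$ for $y\neq z$.
\item $\cH_\lambda=\langle\Delta_w: w\in S_\lambda\rangle=\langle\nabla_w:w\in S_\lambda\rangle$.
\item $\Hom(\nabla_y,\nabla_z)=0$ unless $z\leq y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the theorem of Libedinsky and Williamson \cite{LiWi}. By \eqref{eq:two} we have $\langle R,\Delta_t\rangle=\langle R,B_t\rangle=\langle R,\nabla_t\rangle$. This category is closed under composition, since $B_tB_t\simeq B_t(1)\oplus B_t(-1)$. So $\langle\Delta_y,\Delta_{yt}\rangle$ and $\langle\nabla_y,\nabla_{yt}\rangle$ are stable under composing with it on the right. This gives (2). Induction on the length of $y$ also gives $\nabla_y\in\langle\Delta_{y'}:y'\leq y\rangle$, so (3) follows from (1).
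\end{proof}

We need crossings of thick strands as well. They are given by Rickard complexes, which have the following properties; see \cite{HRW} and \cite[\S5.2]{DW}.

\begin{proposition}\label{prop:rickard}
There are invertible $1$-morphisms $\cs_{a,b}\colon(a,b)\to(b,a)$ in $\cT_{a+b}$, with $\cs_{1,1}=\nabla_t$ and $\cs_{a,0}=\cs_{0,a}=\id$, such that:
\begin{enumerate}
\item Merges and splits on either strand slide through crossings. For example,
\[
\cs_{a+a',b}(\mg_{a,a'}\boxtimes\id_b)\simeq(\id_b\boxtimes\mg_{a,a'})(\cs_{a,b}\boxtimes\id_{a'})(\id_a\boxtimes\cs_{a',b}).
\]
\item Merges absorb crossings: $\mg_{b,a}\cs_{a,b}\simeq\mg_{a,b}(ab)$.
\end{enumerate}
\end{proposition}

Inverting (1) shows that merges and splits also slide through inverse crossings. From (2) we get
\begin{equation}\label{eq:absorb}
B_t\Delta_t\simeq B_t(-1),\qquad \mg_\lambda\nabla_w\simeq\mg_\lambda(\ell(w))\quad\text{for }w\in S_\lambda .
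\end{equation}

\section{Parabolic restriction and the Mackey decomposition}\label{sec:mackey}

Throughout this section we fix $n=d+e$. The letters $\mu,\mu',\rho$ denote compositions of $d$, and $\nu,\nu',\tau$ denote compositions of $e$.

\subsection{Parabolic restriction}

By the K\"unneth formula for bimodule maps, the functor
\begin{equation}\label{eq:par}
\boxtimes\colon\cT(\mu',\mu)\otimes\cT(\nu',\nu)\to\cT(\mu'\sqcup\nu',\mu\sqcup\nu)
\end{equation}
is fully faithful. We call the $1$-morphisms in its image \emph{parabolic}. Composites and adjoints of parabolic $1$-morphisms are parabolic. A \emph{parabolic bimodule} is a retract of a finite sum of products $Z\boxtimes Z'$ of singular Soergel bimodules.

Put $\cA=\cH_{(d,e)}\simeq\cH_d\otimes\cH_e$. A \emph{shuffle} is an element $x\in S_n$ of minimal length in $xS_{(d,e)}$.

\begin{proposition}\label{prop:pi}
The functor \eqref{eq:par} has a right adjoint $\pi$. It takes singular Soergel bimodules to parabolic bimodules. For parabolic $Y$, the natural maps $Y\pi(Z)\to\pi(YZ)$ and $\pi(Z)Y\to\pi(ZY)$ are equivalences.
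\end{proposition}

\begin{proof}
Let $B=B_{t_1}\cdots B_{t_r}$. We claim that for every shuffle $x$, the functor $A\mapsto\Hom(\Delta_xA,B)$ on $\cA$ is represented by a parabolic bimodule $\pi_x(B)$. We induct on $r$. For $r=0$ we have $\pi_1(R)=R$, and $\pi_x(R)=0$ for $x\neq1$ by Lemma~\ref{lem:orth}(1) and (2).

Now let $B=B_tB'$. Since $B_t$ is self-adjoint, the functor is $\Hom(B_t\Delta_x-,B')$. There are three cases.
\begin{itemize}
\item Suppose that $tx$ is not a shuffle. Then $tx=xt'$ for a simple transposition $t'\in S_{(d,e)}$, and the two strands exchanged by $t'$ run in parallel through $x$. Sliding a merge and a split along them gives $B_t\Delta_x\simeq\Delta_xB_{t'}$. So $\pi_x(B)=B_{t'}\pi_x(B')$.
\item Suppose that $tx$ is a shuffle and $tx>x$. Then \eqref{eq:two} gives a fiber sequence $\Delta_{tx}\to B_t\Delta_x\to\Delta_x(1)$. So the functor is represented by an extension of $\pi_{tx}(B')$ by $\pi_x(B')(-1)$. Extensions in $\cA$ between bimodules split.
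\item Suppose that $tx$ is a shuffle and $tx<x$. Then $B_t\Delta_x\simeq B_t\Delta_{tx}(-1)$ by \eqref{eq:absorb}, and we are in the previous case.
\end{itemize}
This proves the claim. Taking $x=1$, and passing to sums, retracts and cones, proves the first two assertions for $\cH_n$.

For $Z_0\in\cH_n$, adjunction shows that $\mg_{\mu\sqcup\nu}\pi(Z_0)\spl_{\mu'\sqcup\nu'}$ represents $\Hom(-,\mg_{\mu\sqcup\nu}Z_0\spl_{\mu'\sqcup\nu'})$ on parabolic $1$-morphisms. By Observation~\ref{obs:retract}, the first two assertions follow in general. The last one holds because $Y$ has parabolic adjoints on both sides.
\end{proof}

\begin{remark}
The second assertion is an algebraic form of the purity of hyperbolic localization \cite{Bra}.
\end{remark}

\begin{observation}\label{obs:test}
Up to shifts, parabolic $1$-morphisms are generated by those of the form $\mg_{\mu\sqcup\nu}A\spl_{\mu'\sqcup\nu'}$ with $A\in\cA$. So $\pi(Z)=0$ if and only if $\Hom(\mg_{\mu\sqcup\nu}\nabla_v,Z\mg_{\mu'\sqcup\nu'})=0$ for all $v\in S_{(d,e)}$.
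\end{observation}

\subsection{Shuffle complexes}

Let $\Lambda(N,d)$ be the set of compositions of $d$ with $N$ entries. We write $\mu'\geq\mu$ if $\mu'_1+\dots+\mu'_i\geq\mu_1+\dots+\mu_i$ for all $i$.

\begin{definition}\label{def:I}
Let $\mu\in\Lambda(N,d)$ and $\nu\in\Lambda(N,e)$. Put $\lambda=\mu+\nu$ and $\gamma=(\mu_1,\nu_1,\dots,\mu_N,\nu_N)$. Let $\sigma\colon\mu\sqcup\nu\to\gamma$ be the composite of one crossing $\cs_{\mu_j,\nu_i}$ for each pair $i<j$. Let $g=\mg_{\mu_1,\nu_1}\boxtimes\dots\boxtimes\mg_{\mu_N,\nu_N}\colon\gamma\to\lambda$. The \emph{shuffle complex} is
\[
I_{\mu,\nu}=g\sigma\colon\mu\sqcup\nu\to\lambda .
\]
\end{definition}

The possible orders of the crossings in $\sigma$ differ only by commuting distant crossings, so $\sigma$ is well defined. Let $x_\mu$ be its underlying permutation. This is the shuffle which sends $\{1,\dots,d\}$ to the union, over $i$, of the first $\mu_i$ elements of the $i$-th block of $\lambda$. For fixed $\lambda$, the $x_\mu$ are the minimal representatives of $S_\lambda\backslash S_n/S_{(d,e)}$. Sliding all merges through $\sigma$ gives
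\begin{equation}\label{eq:thin}
\sigma\,\mg_{\mu\sqcup\nu}\simeq\mg_\gamma\nabla_{x_\mu},\qquad I_{\mu,\nu}\,\mg_{\mu\sqcup\nu}\simeq\mg_\lambda\nabla_{x_\mu}.
\end{equation}

\begin{lemma}\label{lem:bruhat}
Let $\mu+\nu=\mu'+\nu'=\lambda$, $w\in S_\lambda$ and $v\in S_{(d,e)}$. Suppose that $\Hom(\nabla_{x_\mu}\nabla_v,\nabla_w\nabla_{x_{\mu'}})\neq0$. Then $\mu'\geq\mu$. If $\mu'=\mu$, then $w\in S_\gamma$.
\end{lemma}

\begin{proof}
Lengths add in $x_\mu v$ and in $wx_{\mu'}$, so $wx_{\mu'}\leq x_\mu v$ by Lemma~\ref{lem:orth}(3). Hence, for every $r$, the set $wx_{\mu'}\{1,\dots,d\}$ has at least as many elements in $\{1,\dots,r\}$ as $x_\mu\{1,\dots,d\}$ does. Taking $r=\lambda_1+\dots+\lambda_i$ gives $\mu'\geq\mu$. If $\mu'=\mu$, then taking $r=\lambda_1+\dots+\lambda_{i-1}+\mu_i$ shows that $w$ preserves the first $\mu_i$ elements of the $i$-th block.
\end{proof}

\begin{proposition}\label{prop:mackey}
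Fix $\lambda\in\Lambda(N,n)$, and let $\mu+\nu=\mu'+\nu'=\lambda$.
\begin{enumerate}
\item The unit induces an equivalence $\id\to\pi(I_{\mu,\nu}^\vee I_{\mu,\nu})$.
\item We have $\pi(I_{\mu,\nu}^\vee I_{\mu',\nu'})=0$ unless $\mu'\geq\mu$.
\item For all $\rho$ and $\tau$, the category $\cT(\rho\sqcup\tau,\lambda)$ is generated by the objects $I_{\mu,\nu}Y$, where $\mu+\nu=\lambda$ and $Y$ is parabolic.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with (2). By Observation~\ref{obs:test} and \eqref{eq:thin}, we must show that
\[
\Hom(\mg_\lambda\nabla_{x_\mu}\nabla_v,\mg_\lambda\nabla_{x_{\mu'}})\simeq\Hom(\nabla_{x_\mu}\nabla_v,\mg_\lambda^\vee\mg_\lambda\nabla_{x_{\mu'}})
\]
vanishes for all $v\in S_{(d,e)}$. Since $\mg_\lambda^\vee\mg_\lambda\in\langle\nabla_w:w\in S_\lambda\rangle$, this follows from Lemma~\ref{lem:bruhat}.

For (1), let $C$ be the cofiber of the unit $\id_\gamma\to g^\vee g$. As $\sigma$ is invertible, we must show that $\pi(\sigma^{-1}C\sigma)=0$. Put $Y=\mg_\gamma^\vee C\mg_\gamma$. By Observation~\ref{obs:test} and \eqref{eq:thin}, it is enough to show that
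\begin{equation}\label{eq:need}
\Hom(\nabla_{x_\mu}\nabla_v,Y\nabla_{x_\mu})=0\qquad\text{for all }v\in S_{(d,e)}.
\end{equation}
The object $Y$ is the cofiber of a map $\mg_\gamma^\vee\mg_\gamma\to\mg_\lambda^\vee\mg_\lambda$, so it lies in $\cH_\lambda$. Composition with $g$ induces an equivalence $\Hom(\mg_\gamma,\mg_\gamma)\to\Hom(\mg_\lambda,\mg_\lambda)$, because both sides are $R$ acting by right multiplication. Hence $\Hom(\mg_\gamma,C\mg_\gamma)=0$. By \eqref{eq:absorb}, this gives $\Hom(\nabla_w,Y)=0$ for all $w\in S_\gamma$.

By Lemma~\ref{lem:orth}, we may apply Observation~\ref{obs:formal}(2) to the subcategories $\cD'=\cH_\gamma$ and $\cD''=\langle\nabla_w:w\in S_\lambda\setminus S_\gamma\rangle$ of $\cH_\lambda$. We conclude that $Y\in\cD''$. Now \eqref{eq:need} follows from Lemma~\ref{lem:bruhat}.

For (3), Observation~\ref{obs:retract} and Lemma~\ref{lem:orth}(2) show that the category is generated by the objects $\mg_\lambda\nabla_y\spl_{\rho\sqcup\tau}$ with $y\in S_n$. Write $y=wx_\mu v$, where $w\in S_\lambda$, $v\in S_{(d,e)}$ and the lengths add. By \eqref{eq:absorb} and \eqref{eq:thin}, the object is a shift of $I_{\mu,\nu}\,\mg_{\mu\sqcup\nu}\nabla_v\spl_{\rho\sqcup\tau}$.
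\end{proof}

\begin{observation}\label{obs:sod}
For parabolic $Y$ and $Y'$, Proposition~\ref{prop:pi} gives
\[
\Hom(I_{\mu,\nu}Y,I_{\mu',\nu'}Y')\simeq\Hom(Y,\pi(I_{\mu,\nu}^\vee I_{\mu',\nu'})Y').
\]
So composition with $I_{\mu,\nu}$ is fully faithful on parabolic $1$-morphisms, and the images form a semiorthogonal decomposition of $\cT(\rho\sqcup\tau,\lambda)$. For $N=1$ this says that composition with $\mg_{d,e}$ is fully faithful on parabolic $1$-morphisms with target $(d,e)$.
\end{observation}

\subsection{Composing with the Chevalley bimodules}

We first extend the second sequence of \eqref{eq:two} to thick strands. Terms which involve a negative label are zero.

\begin{lemma}\label{lem:thick}
For $a+b=n\geq1$ there are fiber sequences
\begin{align*}
(\id_1\boxtimes\mg_{a-1,b})(\spl_{1,a-1}\boxtimes\id_b)(-b)&\to\spl_{1,n-1}\mg_{a,b}\to(\id_1\boxtimes\mg_{a,b-1})(\cs_{a,1}\boxtimes\id)(\id_a\boxtimes\spl_{1,b-1}),\\
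(\mg_{a,b-1}\boxtimes\id_1)(\id_a\boxtimes\spl_{b-1,1})(-a)&\to\spl_{n-1,1}\mg_{a,b}\to(\mg_{a-1,b}\boxtimes\id_1)(\id\boxtimes\cs_{1,b})(\spl_{a-1,1}\boxtimes\id_b).
\end{align*}
\end{lemma}

\begin{proof}
We prove the first sequence; the second is its mirror image. The cases $a=0$ and $b=0$ are trivial. Otherwise, take $(d,e)=(a,b)$ and $\lambda=(1,n-1)$. There are two shuffle complexes,
\[
I'=\id_1\boxtimes\mg_{a-1,b},\qquad I''=(\id_1\boxtimes\mg_{a,b-1})(\cs_{a,1}\boxtimes\id),
\]
for $\mu=(1,a-1)$ and $\mu=(0,a)$ respectively. Let $Z=\spl_{1,n-1}\mg_{a,b}$. Observations~\ref{obs:formal}(2) and \ref{obs:sod} give a fiber sequence $I'Y'\to Z\to I''Y''$. Here $Y'$ represents $\Hom(I'-,Z)$ and $Y''$ corepresents $\Hom(Z,I''-)$ on parabolic $1$-morphisms.

Associativity and Proposition~\ref{prop:rickard}(2) give
\[
\mg_{1,n-1}I'\simeq\mg_{a,b}(\mg_{1,a-1}\boxtimes\id_b),\qquad \mg_{1,n-1}I''\simeq\mg_{a,b}(\id_a\boxtimes\mg_{1,b-1})(a).
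\]
We now use \eqref{eq:adj} and the full faithfulness of composition with $\mg_{a,b}$. For parabolic $Y$ we get
\begin{align*}
\Hom(I'Y,Z)&\simeq\Hom\big((\mg_{1,a-1}\boxtimes\id_b)Y(n-1),\id\big)\simeq\Hom\big(Y,(\spl_{1,a-1}\boxtimes\id_b)(-b)\big),\\
\Hom(Z,I''Y)&\simeq\Hom\big(\id,(\id_a\boxtimes\mg_{1,b-1})Y(a-n+1)\big)\simeq\Hom(\id_a\boxtimes\spl_{1,b-1},Y).
\end{align*}
This identifies $Y'$ and $Y''$.
\end{proof}

Let $\alpha_i=\varepsilon_i-\varepsilon_{i+1}\in\mathbb Z^N$. The \emph{Chevalley bimodules} $E_i\colon\lambda\to\lambda+\alpha_i$ and $F_i\colon\lambda\to\lambda-\alpha_i$ are the identity outside the entries $i$ and $i+1$. On those entries they are
\[
E_i=(\mg_{\lambda_i,1}\boxtimes\id)(\id\boxtimes\spl_{1,\lambda_{i+1}-1}),\qquad F_i=(\id\boxtimes\mg_{1,\lambda_{i+1}})(\spl_{\lambda_i-1,1}\boxtimes\id).
\]

\begin{proposition}\label{prop:coproduct}
There are fiber sequences
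\begin{align*}
I_{\mu+\alpha_i,\nu}(E_i\boxtimes\id)(\nu_i-\nu_{i+1})&\to E_iI_{\mu,\nu}\to I_{\mu,\nu+\alpha_i}(\id\boxtimes E_i),\\
I_{\mu,\nu-\alpha_i}(\id\boxtimes F_i)(\mu_{i+1}-\mu_i)&\to F_iI_{\mu,\nu}\to I_{\mu-\alpha_i,\nu}(F_i\boxtimes\id).
\end{align*}
\end{proposition}

\begin{proof}
In $E_iI_{\mu,\nu}$, the strands $\mu_{i+1}$ and $\nu_{i+1}$ merge, and then a strand of thickness one splits off to the left. Apply the first sequence of Lemma~\ref{lem:thick} there. In each of the two resulting terms, slide the new split through $\sigma$ to the source.

In the first term, which carries the shift $(-\nu_{i+1})$, the thin strand leaves $\mu_{i+1}$ and crosses $\nu_1,\dots,\nu_i$. It then merges with $\mu_i$ and $\nu_i$. We may perform its crossing with $\nu_i$ last. The merge absorbs this crossing and produces the shift $(\nu_i)$. Now $\mu_i$ and the thin strand both cross exactly $\nu_1,\dots,\nu_{i-1}$. We merge these two first and slide their merge to the source. The result is $I_{\mu+\alpha_i,\nu}(E_i\boxtimes\id)(\nu_i-\nu_{i+1})$.

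In the second term, the thin strand leaves $\nu_{i+1}$ and crosses $\mu_N,\dots,\mu_{i+1}$. These are exactly the strands that $\nu_i$ crosses. Merging it with $\nu_i$ first and sliding this merge to the source gives $I_{\mu,\nu+\alpha_i}(\id\boxtimes E_i)$.

For $F_i$, apply the second sequence of Lemma~\ref{lem:thick} to $(a,b)=(\mu_i,\nu_i)$. In the first term, which carries the shift $(-\mu_i)$, the thin strand leaves $\nu_i$. Its crossing with $\mu_{i+1}$ is absorbed and produces the shift $(\mu_{i+1})$, after which the thin strand joins $\nu_{i+1}$. In the second term, the thin strand leaves $\mu_i$ and crosses $\nu_1,\dots,\nu_i$, just as $\mu_{i+1}$ does. It joins $\mu_{i+1}$ with no shift.
\end{proof}

\section{The $(\infty,2)$-category of polynomial 2-representations}\label{sec:poly}

In this section we define polynomial $2$-representations and compare them with $2$-representations in the sense of Khovanov--Lauda and Rouquier.

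\subsection{Polynomial 2-representations}

Let $\sSBim(N,d)\subset\sSBim_d$ and $\cT_{N,d}\subset\cT_d$ be the full subcategories on the objects $\Lambda(N,d)$. The first categorifies the $q$-Schur algebra \cite{Wil,MSV}. Recall that modules over this algebra are the polynomial representations of $U_q(\gl_N)$ of degree $d$.

\begin{definition}\label{def:poly}
A \emph{polynomial $2$-representation} of $\gl_N$ of degree $d$ is a $\cV$-enriched functor $M\colon\cT_{N,d}\to\cV$. Its \emph{weight categories} are its values $M_\lambda$. We put
\[
\Rep_N=\prod_{d\geq0}\Fun(\cT_{N,d},\cV).
\]
\end{definition}

The category $\Rep_N$ is presentable and tensored over $\cV$, so in particular it is an $(\infty,2)$-category. The Chevalley bimodules make
\[
K(M)=\bigoplus_\lambda K_0(M_\lambda)\otimes_{\mathbb Z[q^{\pm1}]}\mathbb Q(q)
\]
a polynomial $U_q(\gl_N)$-module, where $q$ acts as the shift $(1)$.

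\begin{definition}\label{def:heart}
A \emph{heart} of $M$ is a family of full generating subcategories $M_\lambda^\heartsuit\subset M_\lambda$ whose mapping complexes are concentrated in homological degree zero. We require the family to be closed under sums, retracts, grading shifts and the action of $\sSBim(N,d)$. We call $M$ \emph{additive} if it has a heart. We call $M$ \emph{finitary} if it has a heart with finite-dimensional graded hom spaces and finitely many indecomposable objects up to shift.
\end{definition}

A heart is an ordinary $2$-functor from $\sSBim(N,d)$ to additive categories, and $M_\lambda\simeq\Kb(M_\lambda^\heartsuit)$ by Observation~\ref{obs:formal}(1). Conversely, applying $\Kb$ to such a $2$-functor gives an additive polynomial $2$-representation.

\subsection{Finitary 2-representations are polynomial}

Let $N\geq2$, and let $\cU$ be the Khovanov--Lauda--Rouquier $2$-category of $\fsl_N$, with the signs for which it acts on flag varieties in \cite[\S6]{KL}. A \emph{finitary $2$-representation} of $\cU$ is a graded $2$-functor to idempotent-complete additive categories which is zero in all but finitely many weights. Each weight category must have finite-dimensional graded hom spaces and finitely many indecomposable objects up to shift.

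Given $d$, we label the weights in the corresponding coset of the root lattice by the $\lambda\in\mathbb Z^N$ with sum $d$. We use the following results of \cite[\S3 and \S6]{KL}; see also \cite{MSV}, and \cite{HRW} for our grading shifts.

\begin{enumerate}
\item[(U1)] The generators $\mathcal E_i$ and $\mathcal F_i$ are biadjoint up to shift. We have $\mathcal E_i\mathcal F_j\simeq\mathcal F_j\mathcal E_i$ for $i\neq j$. In each weight, one of $\mathcal E_i\mathcal F_i$ and $\mathcal F_i\mathcal E_i$ is the direct sum of the other and some shifts of the identity.
\item[(U2)] There is a $2$-functor $\Phi\colon\cU\to\sSBim(N,d)$ with $\Phi(\mathcal E_i)=E_i$ and $\Phi(\mathcal F_i)=F_i$. It sends the weights outside $\Lambda(N,d)$ to zero.
\item[(U3)] The commutative algebra $\End(1_\lambda)$ is generated by elements $b_{i,r}$ of degree $2r$, for $1\leq i<N$ and $r\geq1$. These are the normalized coefficients of the logarithms of the bubble series. The image $\Phi(b_{i,r})$ is the $r$-th power sum of the variables in block $i$ minus that of the variables in block $i+1$.
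\end{enumerate}

\begin{theorem}\label{thm:finitary}
Let $M$ be a finitary $2$-representation of $\cU$ whose weights lie in one coset of the root lattice. For every sufficiently large $d$ in the corresponding class modulo $N$, the action factors through $\Phi$. Thus $M$ is the heart of a finitary polynomial $2$-representation of degree $d$.
\end{theorem}

The fullness of $\Phi$, which is proved along the way, is due to Webster \cite{WebSchur}.

\begin{proof}
Let $S$ be the finite set of weights of $M$. Choose $D\geq0$ such that, for $\lambda\in S$, the identity functor of $M_\lambda$ has no endomorphisms of degree greater than $D$. Replacing $d$ by $d+N$ adds $(1,\dots,1)$ to the label of each weight. So for large $d$ we have $2\min_i\lambda_i\geq D$ for all $\lambda\in S$. In particular $S\subset\Lambda(N,d)$.

Form $\cU^\sharp$ by tensoring all graded spaces of $2$-morphisms with $k[p_1,p_2,\dots]$, where $\deg p_r=2r$. Let $p_r$ act on $M$ by zero, and put $\Phi(p_r)=x_1^r+\dots+x_d^r$. This extends $\Phi$, because symmetric polynomials act in the same way on both sides of a singular Soergel bimodule. We claim that for all $1$-morphisms $X,Y$ of $\cU^\sharp$ with the same source and target:
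\begin{enumerate}
\item[(a)] the map $\Phi\colon\Hom(X,Y)\to\Hom(\Phi X,\Phi Y)$ is surjective;
\item[(b)] its kernel acts by zero on $M$.
\end{enumerate}

First let $X=Y=1_\lambda$. We may assume that $\lambda\in\Lambda(N,d)$ for (a), and that $\lambda\in S$ for (b). As $k$ has characteristic zero, the images of the $b_{i,r}$ and $p_r$ span the same space as the power sums of the $N$ blocks. So the map from the free polynomial ring $k[b_{i,r},p_r]$ to $R^\lambda$ is surjective, and it is injective in degrees at most $2\min_i\lambda_i$. The first statement gives (a). The second shows that the kernel lies in degrees greater than $D$, which gives (b).

In general, adjunction reduces us to $X=1_\lambda$. We use descending induction on $\lambda$ with respect to $\geq$, over the finite set $\Lambda(N,d)$ for (a) and over $S$ for (b). Outside these sets the claims are trivial. By (U1), $Y$ is a retract of a sum of shifts of $1_\lambda$ and of $1$-morphisms $\mathcal F\mathcal E$. Here $\mathcal E\colon\lambda\to\lambda'$ is a nonempty word in the $\mathcal E_i$, and $\mathcal F\colon\lambda'\to\lambda$ is a word in the $\mathcal F_i$. So we may take $Y=\mathcal F\mathcal E$. Biadjointness gives, up to shift, an isomorphism
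\[
\Hom(1_\lambda,\mathcal F\mathcal E)\cong\Hom(1_{\lambda'},\mathcal E\mathcal F),
\]
which is compatible with every $2$-functor. Since $\lambda'>\lambda$, both claims follow.

Finally, every $1$-morphism of $\sSBim(N,d)$ is a retract of one in the image of $\Phi$. Indeed, for each double coset, \cite[Proposition 3.9]{BLM} gives a monomial in divided powers of the $E_i$ and $F_i$ whose class in the $q$-Schur algebra is the standard basis element of that double coset plus lower terms. By the classification in \cite{Wil}, this monomial has the corresponding indecomposable bimodule as a summand.

Together with (a), this shows that $\sSBim(N,d)$ is the hom-wise idempotent completion of $\cU^\sharp/\ker\Phi$. By (b), it acts on $M$.
\end{proof}

\section{The braided tensor product}\label{sec:product}

In this section we first construct the product with no bound on the number of parts of a weight. We then show that it descends to $\Rep_N$.

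\subsection{From Soergel bimodules to 2-representations}

Put $\Rep_\infty=\prod_d\Fun(\cT_d,\cV)$. For a composition $\lambda$ of $d$, let $\cC_\lambda=\cT(1^d,\lambda)$. This is a right $\cH_d$-module. The next lemma is an instance of the principle that retracts of objects in a $2$-category do not change its modules; compare \cite{GJF}.

\begin{lemma}\label{lem:morita}
Evaluation at $1^d$ is an equivalence from $\Fun(\cT_d,\cV)$ to the category of left $\cH_d$-modules in $\cV$. Its inverse is given by $M_\lambda=\cC_\lambda\otimes_{\cH_d}M$.
\end{lemma}

\begin{proof}
The formula describes the left adjoint of evaluation, and the unit of this adjunction is an equivalence. So it suffices to show that evaluation is conservative. Let $f\colon M\to M'$ be an equivalence at $1^d$. For $X,Y\in M_\lambda$, Observation~\ref{obs:retract} and \eqref{eq:adj} exhibit $\Hom(X,Y)$, up to shift and naturally in $M$, as a retract of $\Hom(\spl_\lambda X,\spl_\lambda Y)$. So $f_\lambda$ is fully faithful. Every object of $M'_\lambda$ is a retract of an object $\mg_\lambda X'$ with $X'\in M'_{1^d}$, and $\mg_\lambda X'$ lies in the image of $f_\lambda$. So $f_\lambda$ is an equivalence.
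\end{proof}

Let $\cS$ be the $\cV$-enriched category whose objects are the natural numbers, with endomorphism categories $\cH_n$ and all other hom categories zero. It is monoidal under $\boxtimes$. We now use the braiding theorem, stated in our grading conventions.

\begin{theorem}[{\cite[Theorems A and B]{LMRSW}}]\label{thm:LMRSW}
The monoidal structure of $\cS$ lifts to an $\EE_2$-algebra structure in $\cV$-enriched categories whose braiding on $1\boxtimes1$ is $\Delta_t(1)$.
\end{theorem}

Enriched Day convolution \cite{Hin} makes $\Fun(\cS,\cV)$ an $\EE_2$-algebra in presentable $\cV$-module categories, in such a way that the Yoneda embedding is $\EE_2$-monoidal. By Lemma~\ref{lem:morita}, $\Fun(\cS,\cV)\simeq\Rep_\infty$. We denote the resulting product by $\odot$. For $M$ and $P$ of degrees $d$ and $e$, it is induction along $\cA=\cH_d\otimes\cH_e\to\cH_{d+e}$. Therefore
\begin{equation}\label{eq:induction}
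(M\odot P)_\lambda\simeq\cC_\lambda\otimes_\cA(M_{1^d}\otimes P_{1^e}),\qquad M_\mu\otimes P_\nu\simeq(\cC_\mu\otimes\cC_\nu)\otimes_\cA(M_{1^d}\otimes P_{1^e}).
\end{equation}

\begin{observation}\label{obs:free}
Let $V$ be the free $\cH_1$-module. Then $V^{\odot n}$ is the free $\cH_n$-module, so $(V^{\odot n})_\lambda=\cC_\lambda$. Reversing the braiding if necessary, we arrange that the braiding of $V$ with itself is right multiplication by $\nabla_t(-1)$. By the hexagon axioms, the braiding of $V^{\odot d}$ with $V^{\odot e}$ is then right multiplication by $\nabla_w(-de)$, where $w$ is the permutation exchanging the two blocks.
\end{observation}

Through \eqref{eq:induction}, the functor $\boxtimes\colon\cC_\mu\otimes\cC_\nu\to\cC_{\mu\sqcup\nu}$ induces a functor
\[
\inc\colon M_\mu\otimes P_\nu\to(M\odot P)_{\mu\sqcup\nu}.
\]
It is natural in $M$ and $P$, and it commutes with parabolic $1$-morphisms. The following formula computes all the mapping complexes that we need.

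\begin{proposition}\label{prop:hom}
Let $Z\colon\mu\sqcup\nu\to\lambda$ and $Z'\colon\mu'\sqcup\nu'\to\lambda$ be $1$-morphisms of $\cT_{d+e}$. For $X\in M_\mu\otimes P_\nu$ and $X'\in M_{\mu'}\otimes P_{\nu'}$ there is an equivalence, natural in $M$ and $P$,
\[
\Hom(Z\,\inc X,Z'\,\inc X')\simeq\Hom(X,\pi(Z^\vee Z')X').
\]
\end{proposition}

\begin{proof}
The right adjoint $\pi$ of the right $\cA$-linear functor $\cC_\mu\otimes\cC_\nu\to\cC_{\mu\sqcup\nu}$ is lax $\cA$-linear by \cite[Corollary 7.3.2.7]{HA}. Its structure maps are equivalences by Proposition~\ref{prop:pi}. So this is an adjunction of right $\cA$-modules, and tensoring it with $M_{1^d}\otimes P_{1^e}$ gives a right adjoint $\inc^\vee$ of $\inc$.

For $Y\in\cC_{\mu'}\otimes\cC_{\nu'}$, the counit induces a map $\pi(Z^\vee Z')Y\to\pi(Z^\vee Z'Y)$. This is a transformation of right $\cA$-linear functors of $Y$, and it is an equivalence by Proposition~\ref{prop:pi}. Tensoring again, we get $\inc^\vee Z^\vee Z'\,\inc\simeq\pi(Z^\vee Z')$. The result follows by adjunction.
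\end{proof}

\begin{definition}
For $\mu\in\Lambda(N,d)$ and $\nu\in\Lambda(N,e)$, put
\[
\iota_{\mu,\nu}=I_{\mu,\nu}\circ\inc\colon M_\mu\otimes P_\nu\to(M\odot P)_{\mu+\nu}.
\]
\end{definition}

\begin{corollary}\label{cor:sod}
The functors $\iota_{\mu,\nu}$ are fully faithful. For fixed $\lambda=\mu+\nu$ their images generate $(M\odot P)_\lambda$, and $\Hom(\iota_{\mu,\nu}X,\iota_{\mu',\nu'}X')=0$ unless $\mu'\geq\mu$.
\end{corollary}

\begin{proof}
Full faithfulness and the vanishing follow from Propositions~\ref{prop:hom} and \ref{prop:mackey}(1) and (2). The relative tensor product in \eqref{eq:induction} is generated by pure tensors. So generation follows from Proposition~\ref{prop:mackey}(3) with $\rho=1^d$ and $\tau=1^e$.
\end{proof}

Let $j^*\colon\Rep_\infty\to\Rep_N$ be restriction to the weights with $N$ entries.

\begin{proposition}\label{prop:descent}
If $j^*f$ and $j^*f'$ are equivalences, then so is $j^*(f\odot f')$.
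\end{proposition}

\begin{proof}
We may assume that $f$ and $f'$ have degrees $d$ and $e$. Let $\lambda\in\Lambda(N,d+e)$. Any $\mu,\nu$ with $\mu+\nu=\lambda$ have $N$ entries. So $f\odot f'$ is an equivalence on each piece $M_\mu\otimes P_\nu$ of Corollary~\ref{cor:sod}. By Proposition~\ref{prop:hom}, the mapping complex between objects of two pieces is $\Hom(X,\pi(I_{\mu,\nu}^\vee I_{\mu',\nu'})X')$. It is computed in $M_\mu\otimes P_\nu$, naturally in $M$ and $P$, so it is preserved. Now apply Observation~\ref{obs:formal}(1).
\end{proof}

\subsection{Main theorem}

We give $U_q(\gl_N)$ the coproduct
\begin{equation}\label{eq:coproduct}
E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad F_i\mapsto K_i^{-1}\otimes F_i+F_i\otimes1,
\end{equation}
where $K_i$ acts on the weight $\lambda$ by $q^{\lambda_i-\lambda_{i+1}}$. Let $\check R$ be the usual braiding of polynomial modules \cite{Jim}. On the vector representation $L$, with basis $v_1,\dots,v_N$, it is given by
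\begin{equation}\label{eq:R}
\check R(v_i\otimes v_j)=\begin{cases}v_j\otimes v_i&i<j,\\ q\,v_i\otimes v_i&i=j,\\ v_j\otimes v_i+(q-q^{-1})\,v_i\otimes v_j&i>j.\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
For every $N\geq1$, the product $\odot$ descends to an $\EE_2$-monoidal structure on $\Rep_N$, which is $\cV$-linear and preserves colimits in each variable. Let $M$ and $P$ have degrees $d$ and $e$. There are functors $\iota_{\mu,\nu}\colon M_\mu\otimes P_\nu\to(M\odot P)_{\mu+\nu}$, natural in $M$ and $P$, with the following properties.
\begin{enumerate}
\item They are fully faithful. For fixed $\lambda=\mu+\nu$ their images generate $(M\odot P)_\lambda$, and $\Hom(\iota_{\mu,\nu}X,\iota_{\mu',\nu'}X')=0$ unless $\mu'\geq\mu$.
\item There are fiber sequences of functors
\begin{align*}
\iota_{\mu+\alpha_i,\nu}(E_i\otimes\id)(\nu_i-\nu_{i+1})&\to E_i\,\iota_{\mu,\nu}\to\iota_{\mu,\nu+\alpha_i}(\id\otimes E_i),\\
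\iota_{\mu,\nu-\alpha_i}(\id\otimes F_i)(\mu_{i+1}-\mu_i)&\to F_i\,\iota_{\mu,\nu}\to\iota_{\mu-\alpha_i,\nu}(F_i\otimes\id).
\end{align*}
\item The induced map $\kappa\colon K(M)\otimes K(P)\to K(M\odot P)$ is $U_q(\gl_N)$-linear. The braiding $\beta\colon M\odot P\to P\odot M$ satisfies $K(\beta)\circ\kappa=q^{-de}\,\kappa\circ\check R$.
\item If $M$ and $P$ are additive, then so is $M\odot P$. If they are finitary, then so is $M\odot P$. In the finitary case, $\kappa$ is an isomorphism when $k$ is algebraically closed.
\end{enumerate}
\end{theorem}

\begin{proof}
The functor $j^*$ is $\cV$-linear and preserves colimits, so it has a right adjoint. Its left adjoint is fully faithful, because $\cT_{N,d}\subset\cT_d$ is a full subcategory. Hence the right adjoint is fully faithful too, and $j^*$ is a localization. The class of maps that it inverts is stable under the action of $\cV$, and under $\odot$ by Proposition~\ref{prop:descent}. By \cite[Proposition 2.2.1.9]{HA}, the $\cV$-linear $\EE_2$-monoidal structure descends to $\Rep_N$, and $j^*$ is $\EE_2$-monoidal.

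We may therefore compute $M\odot P$ using any extensions of $M$ and $P$ to $\Rep_\infty$, for instance those given by the left adjoint. Then (1) is Corollary~\ref{cor:sod}, and (2) follows from Proposition~\ref{prop:coproduct}.

Next we prove (3). Linearity follows from (2) and \eqref{eq:coproduct}. For the braiding, we first treat powers of $V$. Given a word $\mathbf i=(i_1,\dots,i_n)$ of weight $\lambda$, let $y$ be the shortest permutation which sends each $r$ into the $i_r$-th block of $\lambda$. Define
\[
\kappa_n\colon L^{\otimes n}\to K(V^{\odot n}),\qquad v_{i_1}\otimes\dots\otimes v_{i_n}\mapsto[\mg_\lambda\nabla_y].
\]
If two words of weights $\mu$ and $\nu$ have permutations $y$ and $y'$, then their concatenation has the permutation $x_\mu(y\times y')$, and the lengths add. So \eqref{eq:thin} gives $\kappa\circ(\kappa_d\otimes\kappa_e)=\kappa_{d+e}$. By induction, each $\kappa_n$ is $U_q(\gl_N)$-linear.

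Let $t=(r,r+1)$. We claim that $\kappa_n$ intertwines the operator \eqref{eq:R} in positions $r$ and $r+1$ with right multiplication by $\nabla_t$. If $i_r<i_{r+1}$, then $yt>y$ is the permutation of the transposed word. If $i_r=i_{r+1}$, then $yt=t'y$ for a simple transposition $t'\in S_\lambda$, and \eqref{eq:absorb} gives the factor $q$. The remaining case follows from the first and the relation $[\nabla_t]^2=1+(q-q^{-1})[\nabla_t]$. This proves the claim. By Observation~\ref{obs:free}, the formula in (3) holds for $V^{\odot d}$ and $V^{\odot e}$ on the image of $\kappa_d\otimes\kappa_e$.

In general, an object $X\in M_\lambda$ defines a map $j^*V^{\odot d}\to M$ by $Z\mapsto (Z\spl_\lambda)X$. By Observation~\ref{obs:retract}, this map sends $[\mg_\lambda]$, which lies in the image of $\kappa_d$, to a nonzero multiple of $[X]$. So $K(M)$ is spanned by the images of $L^{\otimes d}$ under such maps, and likewise for $P$. Since $\beta$, $\kappa$ and $\check R$ are natural, (3) follows.

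Finally we prove (4). Choose hearts of $M$ and $P$. Let $Q_\lambda^\heartsuit\subset(M\odot P)_\lambda$ consist of the retracts of finite sums of objects
\begin{equation}\label{eq:gens}
Z\,\inc(X\otimes Y),\qquad X\in M_\mu^\heartsuit,\quad Y\in P_\nu^\heartsuit,
\end{equation}
where $\mu\in\Lambda(N,d)$, $\nu\in\Lambda(N,e)$, and $Z\colon\mu\sqcup\nu\to\lambda$ is a singular Soergel bimodule. These subcategories are closed under shifts and under the action of $\sSBim(N,d+e)$. They generate by (1), since each $I_{\mu,\nu}$ is a bounded complex of such bimodules $Z$.

For two objects of the form \eqref{eq:gens}, Proposition~\ref{prop:pi} shows that $\pi(Z^\vee Z')$ is a parabolic bimodule. By Proposition~\ref{prop:hom}, their mapping complex is therefore a retract of a finite sum of complexes
\[
\Hom(X,bX')\otimes\Hom(Y,b'Y'),
\]
with $b$ in $\sSBim(N,d)$ and $b'$ in $\sSBim(N,e)$. These are concentrated in homological degree zero. So $Q^\heartsuit$ is a heart.

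If the given hearts are finitary, these spaces are also finite-dimensional. Up to shift there are only finitely many indecomposable $X$, $Y$ and $Z$, and each object \eqref{eq:gens} has finitely many indecomposable summands. So $Q^\heartsuit$ is finitary.

Suppose in addition that $k$ is algebraically closed. Then the objects $X\otimes Y$, with $X$ and $Y$ indecomposable, are up to shift the indecomposable objects of the heart of $M_\mu\otimes P_\nu$. Hence $K_0(M_\mu\otimes P_\nu)=K_0(M_\mu)\otimes_{\mathbb Z[q^{\pm1}]}K_0(P_\nu)$. As $K_0$ is additive on the decomposition (1), $\kappa$ is an isomorphism.
\end{proof}

Combining the two theorems gives a statement about $2$-representations in the original sense.

\begin{corollary}
Let $k$ be algebraically closed. Let $M$ and $P$ be finitary $2$-representations of $\cU$, each with weights in one coset of the root lattice, and choose degrees for them as in Theorem~\ref{thm:finitary}. Then the heart of $\Kb(M)\odot\Kb(P)$ is a finitary $2$-representation of $\cU$ which categorifies the tensor product of the corresponding $U_q(\fsl_N)$-modules. On bounded complexes, this product is coherently associative and braided.
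\end{corollary}

\begin{proof}
Apply Theorems~\ref{thm:finitary} and \ref{thm:main}, and restrict the action on the heart along $\Phi$.
\end{proof}

We close with the smallest example.

\begin{example}
Let $N=2$. The weight category $(V\odot V)_{(1,1)}$ is $\cH_2$, and its two pieces are generated by $R$ and $\nabla_t$. They are glued by $\pi(\nabla_t^\vee)=\pi(\Delta_t)$, which is the Koszul complex of $x_1-x_2$. So the decomposition in Theorem~\ref{thm:main}(1) does not split. For $\mu=\nu=(0,1)$ and $\mu=\nu=(1,0)$ respectively, the two sequences in Theorem~\ref{thm:main}(2) are both the sequence $R(-1)\to B_t\to\nabla_t$ of \eqref{eq:two}.
\end{example}

\end{document}
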